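\documentclass{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathrm M}
\newcommand{\Mbar}{\overline M}
\newcommand{\rk}{\operatorname{rk}}

\title{Real-rootedness theorems for combinatorial geometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $h^*$-polynomial of an ample line bundle on the permutohedral variety, restricted to any loopless matroid, has only real roots. For ample line bundles this strengthens the theorem of Eur, Fink, and Larson that the coefficients form a Macaulay vector. The conclusion survives the addition of any nef class of the matroid, including those that do not come from polytopes, and the roots lie in intervals that depend only on the rank. In particular, every lattice polytope whose normal fan is the permutohedral fan has a real-rooted $h^*$-polynomial, although such polytopes need not be Ehrhart positive. The proof rests on a $K$-theoretic analogue of Minkowski's formula for the volume of a polytope in terms of its facets. We also obtain a uniform numerical form of Fujita vanishing for matroids, and a real-rootedness theorem for moduli spaces of stable rational curves.
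\end{abstract}

\maketitle

\section{Introduction}

Let $\M$ be a loopless matroid of rank $r=d+1$ on a set $E$ with $n$ elements. Its \emph{Chow ring} \cite{FY04,AHK18} is
\[
A^\bullet(\M)=\frac{\RR[x_F : F\text{ a nonempty flat}]}{\langle x_Fx_G : F,G\text{ incomparable}\rangle+\langle\, \sum_{F\ni e}x_F : e\in E\,\rangle}.
\]
Set $\alpha=-x_E$, and let $\deg\colon A^\bullet(\M)\to\RR$ be the linear map that vanishes outside degree $d$ and sends $\alpha^d$ to $1$. We call a flat \emph{proper} if it is neither $\emptyset$ nor $E$. If a linear subspace $L$ realizes $\M$, then $A^\bullet(\M)$ is the Chow ring of the wonderful variety $W_L$ \cite{dCP95}. For the Boolean matroid, this variety is the permutohedral variety $X_E$.

Larson, Li, Payne, and Proudfoot \cite{LLPP24} defined Euler characteristics of line bundles on every matroid. These are the values of a polynomial function $D\mapsto\chi(\M,D)$ on $A^1(\M)$, which equals $\chi(W_L,\mathcal O(D))$ when $L$ realizes $\M$ and $D$ is integral. If $\deg(D^d)\neq0$, the \emph{$h^*$-polynomial} of $D$ \cite{EL} is the numerator in
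\[
\sum_{a\ge0}\chi(\M,aD)\,t^a=\frac{h^*(\M,D;t)}{(1-t)^{d+1}}.
\]
Eur, Fink, and Larson proved that its coefficients form a Macaulay vector whenever $D$ is the class of a lattice generalized permutohedron \cite[Theorem B]{EFL}. Their theorem is a $K$-theoretic counterpart of the Hodge theory of matroids. However, Hodge theory produces log-concave sequences, while a Macaulay vector need not be log-concave. We show that for ample classes the $h^*$-polynomial has a property stronger than both: all of its roots are real.

\smallskip
We first specify the divisor classes. A real function $z$ on the flats with $z(\emptyset)=0$ defines the class $D_z=\sum_F z(F)x_F$. For flats $F\subsetneq G$, it induces a class on the minor $(\M|G)/F$, given by the function $H\setminus F\mapsto z(H)-z(F)$. The induced class depends only on $D_z$. We write $D|_F$ and $D/F$ for the classes that $D$ induces on $\M|F$ and $\M/F$.

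A class is \emph{effective} if it is a nonnegative combination of the $x_F$ with $F$ proper. It is \emph{nef} if it induces an effective class on every minor $(\M|G)/F$. This is the convexity condition of \cite[Section 4]{AHK18}. The classes of generalized permutohedra are those for which $z$ extends to a submodular function on all subsets of $E$. They are nef, but in general they fill only part of the nef cone. The class of the standard permutohedron is
\[
\Pi=\sum_{F\text{ proper}}\frac{|F|\,(n-|F|)}{2}\,x_F .
\]

For $d\ge1$, define a polynomial $B_d(t)$ by
\[
\sum_{a\ge0}(a+1)(3a+2)^{d-1}t^a=\frac{B_d(t)}{(1-t)^{d+1}}.
\]
For example, $B_2=2+4t$ and $B_3=4+34t+16t^2$. We will see that $B_d$ has degree $d-1$ and distinct negative roots $\tau_1>\dots>\tau_{d-1}$. Put $\tau_0=0$ and $\tau_d=-\infty$.

\begin{maintheorem}\label{thm:real}
Let $\M$ be a loopless matroid of rank $d+1\ge2$, and let $N\in A^1(\M)$ be nef. Then $h^*(\M,\Pi+N;t)$ has nonnegative coefficients and only real roots. For $1\le j\le d$, its $j$th largest root lies in $[\tau_j,\tau_{j-1}]$, where a polynomial of degree $d-1$ is regarded as having a root at $-\infty$.
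\end{maintheorem}

The intervals depend on neither $\M$ nor $N$. The class $N$ may have real coefficients, and $\M$ need not be realizable.

\begin{corollary}\label{cor:ample}
Let $D\in A^1(\M)$ be the restriction of the class of an ample line bundle on $X_E$, or more generally the sum of such a class and an integral nef class. Then:
\begin{enumerate}[label=(\arabic*)]
\item The polynomial $h^*(\M,D;t)$ is real-rooted. Its coefficients satisfy Newton's inequalities and form a Macaulay vector.
\item The numbers $\chi(\M,aD)$, for $a\ge0$, form a P\'olya frequency sequence. That is, all minors of their Toeplitz matrix are nonnegative.
\end{enumerate}
\end{corollary}

\begin{proof}
An ample line bundle on $X_E$ is given by an integer-valued function $z$ on the subsets of $E$ with
\[
z(S\cup i)+z(S\cup j)-z(S)-z(S\cup\{i,j\})\ge1\qquad\text{for all $S$ and all distinct }i,j\notin S.
\]
For the function $|S|(n-|S|)/2$ the left side is always $1$. The difference of the two functions is therefore submodular, so $D-\Pi$ is nef and Theorem~\ref{thm:real} applies. The coefficients of a real-rooted polynomial in $1+t\,\mathbb Z_{\ge0}[t]$ form a Macaulay vector by \cite{BS07}. Part (2) follows from the Aissen--Schoenberg--Whitney theorem \cite{ASW52}.
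\end{proof}

Three cases of the corollary are worth recording.
\begin{itemize}
\item For the Boolean matroid, every lattice polytope whose normal fan is the permutohedral fan has a real-rooted Ehrhart $h^*$-polynomial. An example is the convex hull of the permutations of any vector with distinct integer entries.
\item If $L$ realizes $\M$ and $W_L$ is embedded by an ample line bundle on $X_E$, then $\chi(\M,aD)$ is the Hilbert function of the homogeneous coordinate ring of $W_L$, by \cite[Theorem A]{EFL}. So the $h$-polynomial of that ring is real-rooted, in every characteristic.
\item The Macaulay property holds on the whole translate $\Pi+\operatorname{Nef}(\M)$ of the nef cone. The degeneration used in \cite{EFL} applies only to the classes of generalized permutohedra.
\end{itemize}

The translation by $\Pi$ cannot be omitted. Real-rootedness fails for some generalized permutohedra, and also for some integral classes in the interior of the nef cone of $\M$. See Section~\ref{sec:examples}.

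\medskip
Our second result says that a fixed shift makes the Euler characteristic coefficientwise positive in all nef directions at once. It is a numerical form of the vanishing theorems of Fujita and Kodaira.

\begin{maintheorem}\label{thm:coeff}
Let $\M$ be a loopless matroid of rank $d+1$, and let $N_1,\dots,N_k\in A^1(\M)$ be nef. Then
\[
\chi\Big(\M,\ \tfrac13\Pi+\sum_i a_iN_i\Big)\qquad\text{and}\qquad(-1)^d\chi\Big(\M,\ -\Pi-\sum_i a_iN_i\Big)
\]
are polynomials in $a_1,\dots,a_k$ with nonnegative coefficients.
\end{maintheorem}

Ferroni found generalized permutohedra $P$ whose Ehrhart polynomials have negative coefficients \cite{Fer22a}. By Theorem~\ref{thm:coeff}, the negative coefficients disappear if one counts the lattice points in the sum of $aP$ and a single copy of the standard permutohedron.

\medskip
Both theorems come from one identity. Minkowski's formula expresses the volume of a polytope as a sum over its facets of height times facet volume. For a matroid it reads $\deg(D^d)=\sum_Fc_F\deg(x_FD^{d-1})$, where $D=\sum_Fc_Fx_F$. The Euler characteristic satisfies an exact analogue, with no correction terms from smaller faces. Let
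\[
K=-r\alpha+\sum_{F\text{ proper}}(\rk F-1)\,x_F
\]
be the canonical class of $\M$. Classes such as $\alpha$, $\Pi$, and $K$ are always taken on the matroid at hand.

\begin{maintheorem}\label{thm:recursion}
Let $\M$ be a loopless matroid of rank $d+1\ge2$, and let $D\in A^1(\M)$. For any real numbers $c_F$ such that $D-K-\alpha=\sum_{F\text{ proper}}c_Fx_F$, we have
\[
d\cdot\chi(\M,D)=\sum_{F\text{ proper}}c_F\ \chi(\M|F,\,D|_F-\alpha)\ \chi(\M/F,\,D/F).
\]
\end{maintheorem}

Here is how Theorem~\ref{thm:real} follows. Iterating Theorem~\ref{thm:recursion} writes $\chi(\M,aD)$ as a positive combination of products $\prod_{i=1}^d(a+\rho_i)$. If every $\rho_i$ were in $[0,1]$, real-rootedness would follow from a theorem of Br\"and\'en \cite{Bra06}. This cannot be arranged, because $\chi(\M,aD)$ may have negative coefficients. We show instead that every $\rho_i$ lies in $[-\frac13,1]$, that at most one exceeds $\frac23$, and that a product with a negative $\rho_i$ always contains the factor $a$. That factor is what makes the negative $\rho_i$ harmless. The three properties together force all the products to have $B_d$ as a common interlacer.

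Our results are numerical, and they concern translates of the nef cone. They do not settle numerical Kawamata--Viehweg vanishing for arbitrary nef and big classes, which Cheng proved in rank three \cite{Che26}. They also do not apply to matroid base polytopes, which are almost never ample, and for which Ferroni conjectured real-rootedness \cite{Fer22b}.

\subsection*{Organization}
Section~\ref{sec:recursion} proves Theorem~\ref{thm:recursion}. Section~\ref{sec:interlacing} establishes the interlacing criterion, and does not involve matroids. Section~\ref{sec:proofs} combines the two to prove Theorems~\ref{thm:real} and~\ref{thm:coeff}. Section~\ref{sec:discussion} gives examples and treats moduli spaces of stable rational curves.

\subsection*{Previous work}
Beck, Jochemko, and McCullough proved that lattice zonotopes have real-rooted $h^*$-polynomials \cite{BJM19}. Li obtained the corresponding result for zonotopal classes on all matroids, including $\Pi$, and for analogous line bundles on $\Mbar_{0,n}$ \cite{Li26}. Li's proof shows that $\chi(\M,aD)$ is \emph{magic positive}, meaning that it is a nonnegative combination of the $a^i(a+1)^{d-i}$, and then Br\"and\'en's theorem applies. Magic positivity is false in our generality (Example~\ref{ex:magic}).

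Real-rootedness is also known for large multiples of any lattice polytope \cite{BW09,BSt10,Joc18}, where the required multiple grows with the dimension. Corollary~\ref{cor:ample} requires no dilation.

Our starting point is the exceptional Hirzebruch--Riemann--Roch formula of \cite{BEST23,LLPP24}. The restriction formula and Serre duality for matroids are due to \cite{LLPP24}; we include short proofs to fix conventions. The use of common interlacers follows \cite{CS07,SV15}.

\section{A recursion for Euler characteristics}\label{sec:recursion}

For a nonempty flat $G$, let $h_G=-\sum_{F\supseteq G}x_F$ be the simplicial generator of \cite{BES24}. Thus $h_E=\alpha$. For any $e\in G$, the linear relations of the Chow ring give
\begin{equation}\label{eq:h}
h_G=\sum_{F\ni e,\ F\not\supseteq G}x_F .
\end{equation}
Given a function $z$, there are unique numbers $y_G$ with $z(F)=-\sum_{\emptyset\ne G\subseteq F}y_G$, and then $D_z=\sum_Gy_Gh_G$. The functions $z$ with $D_z=0$ are those for which $y$ is supported on flats of rank one, and $h_G=0$ for such flats. Hence
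\[
c\Big(\sum_Gy_Gh_G\Big)=\prod_G(1-h_G)^{-y_G}
\]
defines a homomorphism from $A^1(\M)$ to the group of units of $A^\bullet(\M)$. Real powers are given by the binomial series. The Euler characteristic of \cite[Section 1.5]{LLPP24} is
\begin{equation}\label{eq:HRR}
\chi(\M,D)=\deg\Big(\frac{c(D)}{1-\alpha}\Big)=\deg c(D+\alpha).
\end{equation}
We will use no other property of $\chi$. In rank one, $\chi$ is identically $1$. Note also that
\begin{equation}\label{eq:vanish}
\chi(\M,-j\alpha)=\deg\big((1-\alpha)^{j-1}\big)=0\qquad\text{for integers }1\le j\le d.
\end{equation}

For a proper flat $F$, there is a ring homomorphism $\varphi_F\colon A^\bullet(\M)\to A^\bullet(\M|F)\otimes A^\bullet(\M/F)$ such that
\[
\varphi_F(D)=D|_F\otimes1+1\otimes D/F\quad\text{and}\quad\deg(x_F\,\xi)=(\deg\otimes\deg)\,\varphi_F(\xi)
\]
for all $D\in A^1(\M)$ and $\xi\in A^\bullet(\M)$; see \cite[Section 2]{BHMPW22}. The class $h_G$ corresponds to the function that is $-1$ on the flats containing $G$ and $0$ elsewhere. So $\varphi_F(h_G)$ is $h_G\otimes1$ if $G\subseteq F$, and it is $1\otimes h_{(G\vee F)\setminus F}$ otherwise. It follows that
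\begin{equation}\label{eq:pull}
\alpha|_F=0,\qquad\alpha/F=\alpha,\qquad\varphi_F(c(D))=c(D|_F)\otimes c(D/F).
\end{equation}

\begin{proposition}\label{prop:restrict}
For every proper flat $F$ and every $D\in A^1(\M)$,
\[
\chi(\M,D)-\chi(\M,D-x_F)=\chi(\M|F,D|_F)\,\chi(\M/F,D/F).
\]
\end{proposition}

\begin{proof}
We claim that $c(-x_F)=1-x_F/(1-h_F)$. We check this in the ring of power series in the variables $x_G$, modulo only the products of incomparable variables. There it suffices to check the identity after setting to zero all variables outside a maximal chain $\emptyset=F_0\subsetneq F_1\subsetneq\dots\subsetneq F_r=E$. Put $\ell_j=x_{F_j}+\dots+x_{F_r}$. Then $h_G$ becomes $-\ell_j$ for the least $j$ with $G\subseteq F_j$, so the product defining $c(D_z)$ becomes
\[
\prod_{j=1}^r(1+\ell_j)^{z(F_j)-z(F_{j-1})}.
\]
Take $z$ to be $-1$ at $F$ and $0$ elsewhere. If $F$ is not in the chain, the product is $1$. If $F=F_j$, it is $(1+\ell_{j+1})/(1+\ell_j)=1-x_F/(1+\ell_j)$. This proves the claim.

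By \eqref{eq:HRR}, the left side of the proposition is now
\[
\deg\Big(x_F\,\frac{c(D)}{(1-h_F)(1-\alpha)}\Big).
\]
Apply $\varphi_F$, and use \eqref{eq:pull} together with $\varphi_F(h_F)=\alpha\otimes1$.
\end{proof}

\begin{proposition}\label{prop:serre}
For every $D\in A^1(\M)$, we have $\chi(\M,D)=(-1)^d\chi(\M,K-D)$.
\end{proposition}

\begin{proof}
We induct on $d$, the case $d=0$ being trivial. The class $K$ corresponds to the function with value $\rk F-1$ at a proper flat $F$ and value $r$ at $E$. Hence $(K+x_F)|_F=K$ and $(K+x_F)/F=K$. By Proposition~\ref{prop:restrict} and induction,
\begin{align*}
\chi(\M,K-D+x_F)-\chi(\M,K-D)&=\chi(\M|F,K-D|_F)\,\chi(\M/F,K-D/F)\\
&=(-1)^{d-1}\big(\chi(\M,D)-\chi(\M,D-x_F)\big).
\end{align*}
So the polynomial $\chi(\M,D)-(-1)^d\chi(\M,K-D)$ is invariant under translation by every $x_F$, and it is therefore constant. We evaluate it at $D=-\alpha$. By \eqref{eq:vanish}, it remains to show that $\chi(\M,K+\alpha)=0$.

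Pass from $-d\alpha$ to $K+\alpha$ by adding one $x_F$ at a time, taking the proper flats in order of decreasing rank. Just after the $j$th copy of $x_F$ is added, the class induced on $\M|F$ is $-j\alpha$, where $1\le j\le\rk F-1$. By Proposition~\ref{prop:restrict} and \eqref{eq:vanish}, no step changes $\chi$. Thus $\chi(\M,K+\alpha)=\chi(\M,-d\alpha)=0$.
\end{proof}

The right side of \eqref{eq:HRR} extracts a homogeneous component, so it satisfies a form of Euler's identity for homogeneous functions.

\begin{lemma}\label{lem:euler}
If $D+\alpha=\sum_Gy_Gh_G$, then
\[
d\cdot\chi(\M,D)=\sum_Gy_G\big(\chi(\M,D+h_G)-\chi(\M,D)\big).
\]
\end{lemma}

\begin{proof}
Let $\partial$ be the derivation of $A^\bullet(\M)$ that multiplies $A^i(\M)$ by $i$. Then $\deg(\partial\xi)=d\cdot\deg(\xi)$, and
\[
\partial\,c(D+\alpha)=c(D+\alpha)\sum_Gy_G\frac{h_G}{1-h_G}=c(D+\alpha)\sum_Gy_G\big(c(h_G)-1\big).
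\]
Take degrees and use \eqref{eq:HRR}.
\end{proof}

The coefficients $y_G$ have mixed signs, even for ample classes. The purpose of Theorem~\ref{thm:recursion} is to exchange them for the coefficients of the $x_F$, which can be made positive.

\begin{proof}[Proof of Theorem~\ref{thm:recursion}]
Write $D-K-\alpha=\sum_Gy_Gh_G$. Apply Lemma~\ref{lem:euler} to $K-D$, and apply Proposition~\ref{prop:serre} to each term. This gives
\begin{equation}\label{eq:euler2}
d\cdot\chi(\M,D)=\sum_Gy_G\big(\chi(\M,D)-\chi(\M,D-h_G)\big).
\end{equation}
For a proper flat $F$, set $w_F=\chi(\M|F,D|_F-\alpha)\,\chi(\M/F,D/F)$. We claim that, for every nonempty flat $G$ and every $e\in G$,
\begin{equation}\label{eq:telescope}
\chi(\M,D)-\chi(\M,D-h_G)=\sum_{F\ni e,\ F\not\supseteq G}w_F .
\end{equation}
Subtract the terms of \eqref{eq:h} from $D$ one at a time, in order of increasing rank. Let $D'$ be the class just before $x_F$ is subtracted. No flat strictly containing $F$ has been used yet, so $D'/F=D/F$. The flats inside $F$ that have been used are exactly those with $e\in F'\subsetneq F$, and their classes sum to $\alpha$ on $\M|F$. So $D'|_F=D|_F-\alpha$. By Proposition~\ref{prop:restrict}, this step lowers $\chi$ by $w_F$, which proves \eqref{eq:telescope}.

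The case $G=E$ of \eqref{eq:telescope} shows that the sum of $w_F$ over the proper flats containing $e$ does not depend on $e$. Hence $x_F\mapsto w_F$, for $F$ proper, defines a linear functional $w$ on $A^1(\M)$. By \eqref{eq:h} and \eqref{eq:telescope}, the right side of \eqref{eq:euler2} is
\[
\sum_Gy_G\,w(h_G)=w(D-K-\alpha)=\sum_Fc_Fw_F.\qedhere
\]
\end{proof}

\begin{example}
For the Boolean matroid on three elements, $\Pi$ is the class of the regular hexagon. Choosing the $c_F$ symmetrically, Theorem~\ref{thm:recursion} gives
\[
2\,\chi(\M,a\Pi)=3\,(a+\tfrac23)(a+1)+3\,(a+\tfrac13)\,a=2\,(3a^2+3a+1).
\]
\end{example}

\section{An interlacing criterion}\label{sec:interlacing}

It is convenient to use the variable $u=t/(t-1)$, which maps $[-\infty,0]$ onto $[0,1]$ and reverses the order. For a real polynomial $p(a)$, define $\Phi_p(u)$ by
\[
\sum_{a\ge0}p(a)\,t^a=(1-u)\,\Phi_p(u).
\]
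The map $p\mapsto\Phi_p$ is linear, and it sends $\binom aj$ to $(-u)^j$. If $p$ is monic of degree $d$, then $\Phi_p$ is therefore a polynomial of degree $d$ with leading coefficient $(-1)^dd!$. Moreover,
\begin{equation}\label{eq:ends}
\Phi_p(0)=p(0)\qquad\text{and}\qquad\Phi_p(1)=p(-1).
\end{equation}
If $\Phi_p=\gamma\prod_{j=1}^d(u_j-u)$, then
\begin{equation}\label{eq:factor}
(1-t)^{d+1}\sum_{a\ge0}p(a)\,t^a=\gamma\prod_{j=1}^d\big(u_j+(1-u_j)t\big).
\end{equation}
Finally, $t\frac{d}{dt}=u(1-u)\frac{d}{du}$, which gives
\begin{equation}\label{eq:step}
\Phi_{(a+\rho)q}=u(1-u)\,\Phi_q'+(\rho-u)\,\Phi_q .
\end{equation}

When $\Phi_p$ is real-rooted, we list its roots as $u_1(p)\le\dots\le u_d(p)$. For two such polynomials of degree $d$, we write $p\preceq\tilde p$ if $u_j(p)\le u_j(\tilde p)$ for all $j$.

\begin{lemma}\label{lem:step}
Let $q$ be a nonzero polynomial such that all roots of $\Phi_q$ lie in $[0,1]$.
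\begin{enumerate}[label=(\arabic*)]
\item\label{it:mono} For every real $\rho$, the polynomial $\Phi_{(a+\rho)q}$ is real-rooted. If $\rho\le\tilde\rho$, then $(a+\rho)q\preceq(a+\tilde\rho)q$.
\item\label{it:range} Its roots lie in $[0,1]$ if $0\le\rho\le1$. They also lie in $[0,1]$ if $-1\le\rho\le1$ and $q(0)=0$.
\item\label{it:simple} If the roots of $\Phi_q$ are simple and lie in $(0,1)$, then the roots of $\Phi_{(a+\rho)q}$ are simple.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u_1,\dots,u_{k-1}$ be the roots of $\Phi_q$, and set
\[
v_i=\sqrt{u_i(1-u_i)/k},\qquad\lambda=\frac1k\Big(\rho+\sum_i(1-u_i)\Big).
\]
Since $\frac{u(1-u)}{u-u_i}=1-u_i-u+\frac{u_i(1-u_i)}{u-u_i}$, equation \eqref{eq:step} becomes
\begin{equation}\label{eq:secular}
\Phi_{(a+\rho)q}=-k\,\Phi_q\cdot\Big(u-\lambda-\sum_i\frac{v_i^2}{u-u_i}\Big).
\end{equation}
Up to a nonzero scalar, this is the characteristic polynomial of the real symmetric matrix
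\[
S=\begin{pmatrix}\lambda&v^{\mathsf T}\\ v&\operatorname{diag}(u_1,\dots,u_{k-1})\end{pmatrix}.
\]
Increasing $\rho$ adds a positive semidefinite matrix to $S$, so it weakly increases each eigenvalue. This proves \ref{it:mono}.

Let $m_0$ and $m_1$ be the numbers of indices with $u_i=0$ and $u_i=1$. For these indices $v_i=0$. By Schur complements, $S$ is positive semidefinite if
\[
\lambda-\sum_{u_i>0}\frac{v_i^2}{u_i}=\frac{\rho+m_0}{k}
\]
is nonnegative. Similarly, $I-S$ is positive semidefinite if
\[
1-\lambda-\sum_{u_i<1}\frac{v_i^2}{1-u_i}=\frac{1-\rho+m_1}{k}
\]
is nonnegative. If $q(0)=0$, then $m_0\ge1$ by \eqref{eq:ends}. This proves \ref{it:range}.

Under the hypothesis of \ref{it:simple}, every $v_i$ is nonzero. The last factor in \eqref{eq:secular} then has a zero in each of the $k$ open intervals into which the $u_i$ cut the real line.
\end{proof}

\begin{definition}\label{def:admissible}
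Let $0<\epsilon<1$. A product $\prod_{i=1}^d(a+\rho_i)$ is \emph{$\epsilon$-admissible} if:
\begin{enumerate}[label=(\roman*)]
\item $-\epsilon\le\rho_i\le1$ for all $i$;
\item $\rho_i>1-\epsilon$ for at most one $i$;
\item if some $\rho_i$ is negative, then some $\rho_j$ is zero.
\end{enumerate}
\end{definition}

Fix $d\ge1$ and $\epsilon$, and let $T(a)=(a+1)(a+1-\epsilon)^{d-1}$. By Lemma~\ref{lem:step}, \eqref{eq:ends}, and induction, the roots of $\Phi_q$ are simple and lie in $(0,1)$ whenever $q$ is a power of $a+1-\epsilon$. One more step shows that $\Phi_T$ has simple roots
\[
0<\sigma_1<\dots<\sigma_{d-1}<\sigma_d=1.
\]
Put $\sigma_0=0$. When $\epsilon=\frac13$, equation \eqref{eq:factor} shows that $B_d$ has degree $d-1$ and that $\sigma_j$ corresponds to $\tau_j$ under our change of variable.

\begin{proposition}\label{prop:interlace}
Let $p$ be a positive linear combination of $\epsilon$-admissible products of degree $d$. Then $\Phi_p$ is real-rooted, and $\sigma_{j-1}\le u_j(p)\le\sigma_j$ for $1\le j\le d$.
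\end{proposition}

\begin{proof}
Let $T^-(a)=T(a-1)=a(a-\epsilon)^{d-1}$. Because $T(-1)=0$, the generating series of $T^-$ is $t$ times that of $T$. So $\Phi_{T^-}=\frac{u}{u-1}\Phi_T$, which has roots $\sigma_0,\dots,\sigma_{d-1}$. The assertion is therefore that $T^-\preceq p\preceq T$.

Consider two families of products of degree $d$:
\[
\mathcal P_+=\Big\{\prod_{i=1}^d(a+\rho_i):0\le\rho_i\le1\Big\},\qquad
\mathcal P_0=\Big\{a\prod_{i=2}^d(a+\rho_i):-1\le\rho_i\le1\Big\}.
\]
Take a member of either family and remove one factor $a+\rho_i$, keeping the factor $a$ in the case of $\mathcal P_0$. By repeated use of Lemma~\ref{lem:step}\ref{it:range}, the remaining product satisfies the hypothesis of that lemma. So by part \ref{it:mono}, increasing the parameters within either family moves a product upward in the order $\preceq$.

Suppose first that $p$ is a single admissible product. If no $\rho_i$ is negative, then
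\[
T^-\preceq a^d\preceq p\preceq T.
\]
The first comparison takes place in $\mathcal P_0$ and the other two in $\mathcal P_+$, and the last one uses (i) and (ii). If some $\rho_i$ is negative, then $p\in\mathcal P_0$ by (iii). Let $p_+$ be obtained by replacing each negative $\rho_i$ with $0$, so that $p_+$ lies in both families. Then
\[
T^-\preceq p\preceq p_+\preceq T,
\]
where the first two comparisons take place in $\mathcal P_0$ and the last in $\mathcal P_+$.

For a positive combination, we may rescale so that $p$ is monic. By what we have shown, each admissible product satisfies
\begin{equation}\label{eq:signs}
(-1)^j\,\Phi_p(\sigma_j)\ge0\qquad\text{for }0\le j\le d.
\end{equation}
These conditions are linear, so they hold for $p$. Let $\Psi$ be the product of the factors $\frac12(\sigma_{j-1}+\sigma_j)-u$, for $1\le j\le d$. For $\eta>0$, the polynomial $\Phi_p+\eta\Psi$ satisfies \eqref{eq:signs} strictly, so it has one root in each interval $(\sigma_{j-1},\sigma_j)$. As $\Phi_p$ has degree exactly $d$, we may let $\eta$ tend to $0$.
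\end{proof}

\section{Real-rootedness theorems}\label{sec:proofs}

We apply Theorem~\ref{thm:recursion} to a class $D$ and to $D-\alpha$. For this we need expansions of $-K-\alpha$ and $-K-2\alpha$ in the proper flats. For a proper flat $F$, write $s=|F|$ and $k=\rk F$. Averaging the linear relations of the Chow ring gives $\alpha=\sum_F\frac snx_F$. Hence $-K-\alpha=\sum_Fb_Fx_F$ and $-K-2\alpha=\sum_Fb_F'x_F$, where
\[
b_F=\frac{(r-k)s-(k-1)(n-s)}{n},\qquad b_F'=\frac{(r-k-1)s-(k-1)(n-s)}{n}.
\]
If $D=\sum_FD_Fx_F$ is an expansion in the proper flats, then Theorem~\ref{thm:recursion} and \eqref{eq:pull} give
\begin{align}
d\cdot\chi(\M,D)&=\sum_F(D_F+b_F)\ \chi(\M|F,D|_F-\alpha)\ \chi(\M/F,D/F),\label{eq:p}\\
d\cdot\chi(\M,D-\alpha)&=\sum_F(D_F+b'_F)\ \chi(\M|F,D|_F-\alpha)\ \chi(\M/F,D/F-\alpha).\label{eq:q}
\end{align}
We compare $b_F$ and $b_F'$ with the coefficient $\Pi_F=s(n-s)/2$ of $\Pi$.

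\begin{lemma}\label{lem:bounds}
For every proper flat $F$,
\[
-\tfrac13\Pi_F\le b_F'\le\tfrac13\Pi_F\qquad\text{and}\qquad b_F'\le b_F\le\tfrac2r\Pi_F .
\]
If $\rk F=1$, then $b_F>0$. If $r=2$, then $b_F'=0$.
\end{lemma}

\begin{proof}
We have $1\le k\le s$ and $1\le r-k\le n-s$. Therefore
\[
-\frac2n\cdot\frac{s-1}{s}\ \le\ \frac{b_F'}{\Pi_F}\ \le\ \frac2n\cdot\frac{n-s-1}{n-s},\qquad\frac{b_F}{\Pi_F}\le\frac2n\le\frac2r .
\]
Both $s$ and $n-s$ are at most $n-1$, so $|b_F'|/\Pi_F\le\frac{2(n-2)}{n(n-1)}$. This is at most $\frac13$, because $(n-3)(n-4)\ge0$ for every integer $n$. The remaining statements can be read off from the formulas.
\end{proof}

The class $\Pi$ is also represented by the function $-\binom{|F|}2$. From this we see that $\Pi|_F=\Pi$ and $\Pi/F=\Pi$. Nef classes induce nef classes by definition. So the classes of the form $\Pi+N$, with $N$ nef, are preserved by both operations.

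\begin{proposition}\label{prop:expansion}
Suppose that $r\ge2$ and that $D=\Pi+N$ with $N$ nef.
\begin{enumerate}[label=(\arabic*)]
\item\label{it:q} The polynomial $\chi(\M,aD-\alpha)$ is a positive combination of products $a\prod_{i=2}^d(a+\rho_i)$ with $|\rho_i|\le\frac13$.
\item\label{it:p} The polynomial $\chi(\M,aD)$ is a positive combination of $\frac13$-admissible products of degree $d$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $N$ is effective, we can write $D=\sum_FD_Fx_F$ with $D_F\ge\Pi_F>0$ for every proper flat $F$. Apply \eqref{eq:p} and \eqref{eq:q} to $aD$. The linear factors that appear are $D_F(a+\rho_F)$ and $D_F(a+\rho_F')$, where $\rho_F=b_F/D_F$ and $\rho_F'=b_F'/D_F$. By Lemma~\ref{lem:bounds},
\[
-\tfrac13\le\rho_F\le\tfrac2r\qquad\text{and}\qquad|\rho_F'|\le\tfrac13 .
\]
We induct on $r$, recalling that a minor of rank one contributes the factor $1$. If $r=2$, then $\rho_F'=0$ and $0<\rho_F\le1$, so both statements hold. Suppose that $r\ge3$.

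For each $F$, at least one of $\M|F$ and $\M/F$ has rank at least two. In \eqref{eq:q}, that minor supplies the factor $a$ by induction. This proves \ref{it:q}.

Now expand the term of \eqref{eq:p} indexed by $F$, using \ref{it:q} for $\M|F$ and \ref{it:p} for $\M/F$. The parameter $\rho_F$ and the parameters that come from $\M|F$ all lie in $[-\frac13,\frac23]$. So conditions (i) and (ii) of Definition~\ref{def:admissible} are inherited from $\M/F$. If $\rk F\ge2$, then $\M|F$ supplies the factor $a$, and (iii) holds. If $\rk F=1$, then the only new parameter is $\rho_F>0$, and (iii) is inherited from $\M/F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
Let $p(a)=\chi(\M,a(\Pi+N))$. By Proposition~\ref{prop:expansion}, $p$ has degree $d$ and positive leading coefficient. By Proposition~\ref{prop:interlace} with $\epsilon=\frac13$, we have $\Phi_p=\gamma\prod_j(u_j-u)$ with $\gamma>0$ and $u_j\in[\sigma_{j-1},\sigma_j]\subseteq[0,1]$. Then \eqref{eq:factor} gives
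\[
h^*(\M,\Pi+N;t)=\gamma\prod_{j=1}^d\big(u_j+(1-u_j)t\big).
\]
Each factor has nonnegative coefficients, and the $j$th factor has its root in $[\tau_j,\tau_{j-1}]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coeff}]
Write $N_i=\sum_FN_{i,F}\,x_F$ with all $N_{i,F}\ge0$. First let $D=\frac13\Pi+\sum_ia_iN_i$. By Lemma~\ref{lem:bounds}, $D_F+b_F$ and $D_F+b_F'$ are polynomials in the $a_i$ with nonnegative coefficients. Induction on the rank, using \eqref{eq:p} and \eqref{eq:q}, shows that the same holds for $\chi(\M,D)$ and $\chi(\M,D-\alpha)$.

Now let $D=-\Pi-\sum_ia_iN_i$. Since $b_F'\le b_F\le\Pi_F$, the polynomials $-(D_F+b_F)$ and $-(D_F+b_F')$ have nonnegative coefficients. The same induction applies to $(-1)^d\chi(\M,D)$ and $(-1)^d\chi(\M,D-\alpha)$.
\end{proof}

\section{Discussion and examples}\label{sec:discussion}

We first show that the natural weakenings of our hypothesis fail. We then carry the method over to a different compactification.

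\subsection{Examples}\label{sec:examples}

Corollary~\ref{cor:ample} does not extend from ample to nef line bundles on $X_E$.

\begin{example}\label{ex:nef}
Let $\M$ be the uniform matroid of rank $3$ on $n\ge4$ elements. Its wonderful variety is the blow-up of $\PP^2$ at the $\binom n2$ intersection points of $n$ general lines. The negative of the standard simplex has class $\beta=(n-1)\alpha-\sum_{\rk F=2}x_F$. We have
\[
\deg(\beta^2)=\binom{n-1}2\qquad\text{and}\qquad\deg(K\beta)=\frac{(n-1)(n-6)}2 .
\]
Riemann--Roch gives $h^*(\M,\beta;t)=1+(n-3)t+\binom{n-2}2t^2$. Its discriminant is $-(n-1)(n-3)<0$.
\end{example}

Nor is it enough for an integral class to lie in the interior of the nef cone of $\M$. In \cite[Example 5.1]{EFL} there are such classes, in rank $3$, whose $h^*$-polynomials have a negative coefficient.

The next example shows that Theorem~\ref{thm:real} cannot be proved through magic positivity, and that Theorem~\ref{thm:coeff} needs a shift.

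\begin{example}\label{ex:magic}
In Example~\ref{ex:nef}, take $n\ge7$ and $D=\Pi+m\beta$. This class is restricted from an ample line bundle on $X_E$. The coefficient of $a$ in $\chi(\M,aD)$ is $-\frac12\deg(KD)$, which is negative for large $m$.

The same happens for Boolean matroids. The coefficient of $a^i$ in $\chi(\M,aD)$ is a homogeneous polynomial of degree $i$ in $D$. If it is negative at a generalized permutohedron $P$, as in \cite{Fer22a}, then it is negative at $\Pi+mP$ for large $m$.
\end{example}

\subsection{Real-rootedness for moduli spaces of curves}

Let $n\ge3$, and let $\Mbar=\Mbar_{0,n+1}$ be the moduli space of stable rational curves over $\mathbb C$ with marked points $0,1,\dots,n$. It has dimension $d=n-2$. Its boundary divisors $\delta_S$ are indexed by the subsets $S\subsetneq\{1,\dots,n\}$ with $|S|\ge2$. Each is a product $\Mbar_S\times\Mbar^S$ of two smaller moduli spaces, where $\Mbar_S$ carries the points of $S$ and the node, and $\Mbar^S$ carries the other points and the node. On $\Mbar_S$ we let the node play the role of the point $0$.

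Let $\psi$ be the cotangent class at the point $0$, and let $\kappa=K_{\Mbar}+\sum_S\delta_S$ be the log canonical class. Call a real divisor class \emph{boundary nef} if it restricts to a nonnegative combination of boundary divisors on $\Mbar$ and on every factor of every boundary stratum. For example, $\kappa$ and the cotangent classes at the marked points are boundary nef.

\begin{theorem}\label{thm:moduli}
If $N$ is boundary nef and $D=3\kappa+N$, then the polynomial
\[
(1-t)^{d+1}\sum_{a\ge0}\chi(\Mbar,aD)\,t^a
\]
has nonnegative coefficients and only real roots.
\end{theorem}

\begin{proof}
Let $\M$ be the matroid of the complete graph on $\{1,\dots,n\}$, whose flats are set partitions. Its wonderful variety maps birationally onto $\Mbar$ \cite{dCP95,Kap93}, and pullback preserves Euler characteristics. The class $\psi$ pulls back to $\alpha$. The class $\delta_S$ pulls back to the sum of the $x_F$ over the partitions $F$ that have $S$ as a block. For $|R|\ge3$ and distinct $i,j\in R$, set
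\[
h_R=\psi-\sum_{S\supseteq R}\delta_S=\sum_{S\supseteq\{i,j\},\ S\not\supseteq R}\delta_S .
\]
These classes form a basis of the Picard group, and they pull back to simplicial generators. So Lemma~\ref{lem:euler} holds on $\Mbar$.

The proof of Theorem~\ref{thm:recursion} now applies, with Serre duality on $\Mbar$ and the restriction sequences of the $\delta_S$ in place of Propositions~\ref{prop:serre} and~\ref{prop:restrict}. Indeed, two boundary divisors indexed by sets containing $\{i,j\}$ meet only if the sets are nested. Moreover, the $\delta_{S'}$ with $\{i,j\}\subseteq S'\subsetneq S$ sum to $\psi$ on $\Mbar_S$. We conclude that, if $D'-K_{\Mbar}-\psi=\sum_Sc_S\delta_S$, then
\[
d\cdot\chi(\Mbar,D')=\sum_Sc_S\ \chi(\Mbar_S,D'-\psi)\ \chi(\Mbar^S,D'),
\]
where $D'$ is restricted to each factor. The class $\psi$ restricts to $0$ on $\Mbar_S$ and to $\psi$ on $\Mbar^S$, so the analogues of \eqref{eq:p} and \eqref{eq:q} hold. The class $\kappa$ restricts to $\kappa$ on both factors.

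It remains to replace Lemma~\ref{lem:bounds}. Put $s=|S|$. Averaging the relation $\psi=\sum_{S\supseteq\{i,j\}}\delta_S$ over all pairs, and using $K_{\Mbar}=-(n-1)\psi+\sum_S(s-2)\delta_S$, we get $\psi=\sum_S\psi_S\delta_S$ and $\kappa=\sum_S\kappa_S\delta_S$ with
\[
\psi_S=\frac{s(s-1)}{n(n-1)},\qquad\kappa_S=\frac{(s-1)(n-s)}n .
\]
The coefficients of $-K_{\Mbar}-\psi$ and $-K_{\Mbar}-2\psi$ are $b_S=1-\kappa_S-\psi_S$ and $b_S'=b_S-\psi_S$. We have
\[
0\le\frac{1-\psi_S}{\kappa_S}=\frac{n+s-1}{(n-1)(s-1)}\le2\qquad\text{and}\qquad\frac{\psi_S}{\kappa_S}=\frac{s}{(n-1)(n-s)}\le1 .
\]
Hence $-2\kappa_S\le b_S'\le b_S\le\kappa_S$. In addition, $b_S>0$ when $s=2$, and $b_S'=0$ when $n=3$.

Since $D$ has an expansion with coefficients $D_S\ge3\kappa_S$, all the parameters $b_S/D_S$ and $b_S'/D_S$ lie in $[-\frac23,\frac13]$. The induction in Proposition~\ref{prop:expansion} then shows that $\chi(\Mbar,aD)$ is a positive combination of $\frac23$-admissible products. Proposition~\ref{prop:interlace} and \eqref{eq:factor} finish the proof.
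\end{proof}

\end{document}
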